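\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\cM}{{\mathcal M}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\eps}{\varepsilon}
\newcommand\se{\subseteq}
\newcommand\sm{\setminus}

\begin{document}

\title{On the minimum degree of minimal Ramsey graphs\\ for almost all graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a graph $H$ and an integer $q\ge2$, let $s_q(H)$ be the smallest degree of a vertex in a minimal $q$-Ramsey graph for $H$. Burr, Erd\H{o}s and Lov\'asz proved in 1976 that $s_2(K_n)=(n-1)^2$. We determine $s_2(H)$ asymptotically for almost every graph: all but a vanishing proportion of the graphs $H$ on $n$ vertices satisfy
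\[
s_2(H)=(1+o(1))\frac{n^2}{16\log_{4/3}n}.
\]
For every fixed number of colours we show that the typical order of $s_q(H)$ is $n^2/\log n$.

We also find the density at which the random graph $G(n,p)$ ceases to be $q$-Ramsey simple, that is, to satisfy $s_q(H)=q(\delta(H)-1)+1$. It has order $\sqrt{\log n/n}$ for every fixed $q$, and for two colours there is a sharp threshold at $\sqrt{\log n/(2n)}$. This closes a gap left by Boyadzhiyska, Clemens, Das and Gupta.
\end{abstract}

\section{Introduction}

We write $G\to(H)_q$, and call $G$ a $q$-Ramsey graph for $H$, if the edges of $G$ cannot be coloured with $q$ colours without creating a monochromatic copy of $H$. Let $\cM_q(H)$ consist of those $q$-Ramsey graphs for $H$ that are minimal under taking subgraphs. Among the parameters introduced by Burr, Erd\H{o}s and Lov\'asz~\cite{bel} is
\[
s_q(H)=\min\{\delta(G):G\in\cM_q(H)\}.
\]
They showed that $s_2(K_k)=(k-1)^2$. Cliques in more colours have since received much attention, see e.g.~\cite{amsv,fglps,hrs}. For a graph $H$ without isolated vertices one has
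\begin{equation}\label{eq:trivial}
q(\delta(H)-1)+1\le s_q(H)\le r_q(H)-1,
\end{equation}
where $r_q(H)$ is the Ramsey number, as Fox and Lin~\cite{fl} noted for $q=2$. A graph attaining the lower bound is called \emph{$q$-Ramsey simple}. Many bipartite graphs are $2$-Ramsey simple~\cite{fl,grs,szz}, and $s_2(H)$ is also known for certain graphs that are close to cliques~\cite{grs}.

These graphs are very special, and our subject is the value of $s_q(H)$ for a typical graph $H$. Grinshpun~\cite{gr} (see also~\cite{grs}) proved that $G(n,p)$ is asymptotically almost surely (a.a.s.) $2$-Ramsey simple when $\log n/n\ll p\ll n^{-2/3}$. The closest work to ours is by Boyadzhiyska, Clemens, Das and Gupta~\cite{bcdg}. Their results give $q$-Ramsey simplicity for every fixed $q$, both in that range and for $n^{-2/3}\ll p\ll n^{-1/2}$, and they show that simplicity fails for $p\gg\sqrt{\log n/n}$. Two questions remain. Where does simplicity end, and how large is $s_q(G(n,p))$ afterwards?

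The main case of the second question is $p=1/2$, the uniform distribution on graphs with $n$ vertices. Here the two sides of~\eqref{eq:trivial} are linear and exponential in $n$, and to our knowledge the order of magnitude of $s_2(H)$ was not known. We find its asymptotic value.

\begin{theorem}\label{thm:two}
Let $n^{-o(1)}\le p\le1/\sqrt2$, let $b=1/(1-p^2)$ and let $H\sim G(n,p)$. Then a.a.s.
\[
s_2(H)=(1+o(1))\frac{n^2p^2}{4\log_bn}.
\]
In particular, $s_2(H)=(1+o(1))\,n^2/(16\log_{4/3}n)$ for almost every graph $H$ on $n$ vertices.
\end{theorem}

The denominator $4\log_bn$ is, asymptotically, the largest order of two induced subgraphs of $H$ that can be placed edge-disjointly on one vertex set. Using more colours affects only the constant.

\begin{theorem}\label{thm:many}
Let $q\ge2$ and $0<p<1$ be fixed and let $H\sim G(n,p)$. Then a.a.s.\ $s_q(H)=\Theta(n^2/\log n)$.
\end{theorem}

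We answer the first question up to a constant factor for every $q$, and asymptotically for $q=2$. Logarithms without a base are natural.

\begin{theorem}\label{thm:simple}
Let $q\ge2$ and $0<\eps<1$ be fixed, let $p\ge n^{-0.9}$ and let $H\sim G(n,p)$.
\begin{enumerate}
\item[(a)] If $np^2\le\dfrac{(1-\eps)\log n}{2\max\{1,\log q\}}$ then a.a.s.\ $H$ is $q$-Ramsey simple.
\item[(b)] If $np^2\ge\dfrac{(1+\eps)\log n}{2}$ then a.a.s.\ $H$ is not $q$-Ramsey simple.
\end{enumerate}
\end{theorem}

Together with Grinshpun's theorem this shows that, throughout the range $p\gg\log n/n$, being $2$-Ramsey simple has a sharp threshold at $p=\sqrt{\log n/(2n)}$.

Our upper bounds use the method of signal senders. It originates in~\cite{bel}, and we apply it in the way Clemens, Liebenau and Reding~\cite{clr} do to plant a given graph in a minimal Ramsey graph. Senders fix the colouring of a large graph, and a chosen part survives in every minimal Ramsey subgraph because the graph is colourable without it. For us this part is a single vertex, and the work lies in designing the colouring of its neighbourhood. For Theorem~\ref{thm:two} we take disjoint red copies of a neighbourhood graph of $H$ and supply each with a small number of spare vertices. The spare vertices cost nothing asymptotically, but they ensure that whenever such a copy cannot be completed in red there is room for a piece of a blue copy with almost $4\log_bn$ vertices.

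In Section~\ref{sec:prelim} we reduce the problem to the construction of colour patterns. Section~\ref{sec:dense} contains the proofs of Theorems~\ref{thm:two} and~\ref{thm:many}, and Section~\ref{sec:simple} that of Theorem~\ref{thm:simple}. We close with the cases that remain open.

\section{Preliminaries}\label{sec:prelim}

{\bf Notation.}
We write $N(u)$ for the neighbourhood of a vertex $u$ and put $N[u]=N(u)\cup\{u\}$. For $u\in V(H)$ let $F_u=H[N(u)]$. Copies of graphs need not be induced. An edge-colouring without a monochromatic copy of $H$ is \emph{$H$-free}. As in~\cite{fglps}, a \emph{colour pattern} on a set $S$ is a sequence $\Gamma_1,\dots,\Gamma_q$ of edge-disjoint graphs on $S$. Classes of a partition may be empty.

Besides Chernoff's inequality we need the following form of Janson's inequality, due to Riordan and Warnke~\cite{rw}.

\begin{lemma}\label{lem:janson}
Let $A_1,\dots,A_m$ be decreasing events in $G(n,p)$. Put $\mu=\sum_i\Pr(A_i)$, and let $\overline\Delta$ be the sum of $\Pr(A_i\cap A_j)$ over all ordered pairs such that $i=j$ or $A_i$ and $A_j$ are dependent. Then the probability that no $A_i$ occurs is at most $\exp(-\mu^2/(2\overline\Delta))$.
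\end{lemma}

\noindent{\bf Signal senders.}
A \emph{positive (negative) signal sender} for $H$ and $q$ is a graph with two distinguished \emph{signal edges} which has an $H$-free $q$-colouring, and in which every such colouring gives the signal edges equal (distinct) colours. Building on~\cite{bel,bnr}, R\"odl and Siggers~\cite{rs} proved the following.

\begin{lemma}\label{lem:senders}
If $H$ is $3$-connected and $q\ge2$, then there are positive and negative signal senders for $H$ and $q$ whose signal edges are arbitrarily far apart.
\end{lemma}

All our lower bounds come from a standard observation.

\begin{observation}\label{obs}
There is a colour pattern $\Gamma_1,\dots,\Gamma_q$ on a set $S$ of size $s_q(H)$ such that, for every partition $S=V_1\cup\dots\cup V_q$, some $\Gamma_i[V_i]$ contains a copy of some $F_u$.
\end{observation}

Indeed, let $v$ have degree $s_q(H)$ in $G\in\cM_q(H)$, and restrict an $H$-free colouring of $G-v$ to $S=N(v)$. Giving colour $i$ to the edges from $v$ to $V_i$, for all $i$, creates a monochromatic copy of $H$, in which $v$ plays the role of some vertex $u$.

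For random graphs there is a partial converse. Call a copy of a graph $F$ in $\Gamma_i$ \emph{open} if its vertices have no common neighbour in $\Gamma_i$. A pattern \emph{forces} $F$ if, for every partition $S=V_1\cup\dots\cup V_q$, there is an $i$ such that $\Gamma_i$ has an open copy of $F$ inside $V_i$. The construction in the next proof was used for sparse graphs in~\cite{bcdg,grs}. We need it for dense graphs too, and for patterns much larger than $H$.

\begin{lemma}\label{lem:transfer}
Fix $0<\beta<1$ and $q\ge2$, and let $\log n/n\ll p\le1-\beta$. Then a.a.s.\ $H\sim G(n,p)$ satisfies $s_q(H)\le|S|$ whenever $S$ carries a colour pattern $\Gamma_1,\dots,\Gamma_q$ such that
\begin{enumerate}
\item[(P1)] the pattern forces $F_u$ for some $u\in V(H)$; and
\item[(P2)] no $\Gamma_i$ contains a copy of a graph $H[X]$ with $|X|>(1-\beta)n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eta=\beta^2/20$. A.a.s.\ $H$ is $3$-connected and has the following properties.
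\begin{enumerate}
\item[(R1)] $|N(v)\sm(N[v']\cup N[v''])|\ge\beta^2np/2$ whenever $v\notin\{v',v''\}$.
\item[(R2)] Every set $M$ of at most $2\eta n$ vertices spans at most $2\eta np|M|$ edges.
\item[(R3)] If $X,Y$ are disjoint sets of size at least $\eta n$ and $\theta:X\cup Y\to V(H)$ is an injection without fixed points in $X$, then $\theta$ maps some edge between $X$ and $Y$ to a non-edge.
\end{enumerate}
The first two follow from Chernoff's inequality and a union bound. For (R3), at most $n$ of the pairs $e$ between $X$ and $Y$ satisfy $\theta(e)=e$. We can greedily select a third of the others so that the selected pairs and their images are all distinct. Thus the failure probability is at most $(1-\beta p)^{(\eta^2n^2-n)/3}$ for each of the at most $(3n)^n$ choices of $X,Y,\theta$. Note that (R3) provides an edge between any two disjoint sets of size at least $\eta n$.

Take a pattern as in the statement. For every $i$, extend each open copy of $F_u$ in $\Gamma_i$ to a copy of $H-u$ in colour $i$, using a separate set of new vertices for $V(H)\sm N[u]$ each time. Call the resulting coloured graph $G_0$.

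We show that this colouring is $H$-free. Suppose that $\psi$ embeds $H$ into colour $i$. By (P2), at least $\beta n$ vertices are mapped outside $S$. The graph they induce in $H$ has a component $Y$ with at least $2\eta n+1$ vertices, as otherwise its components could be divided into two sets of at least $\eta n$ vertices each. The set $\psi(Y)$ consists of new vertices of a single copy $A$ of $H-u$. Identify $V(A)$ with $V(H)\sm\{u\}$ and let $M=\{v:\psi(v)\ne v\}$, so that $u\in M$.

Fewer than $\eta n$ vertices have no neighbour in $Y$, and all other vertices are mapped into $A$. If $\lceil\eta n\rceil$ of the latter belonged to $M$, they would form a set $X$ such that $X$, $Y\sm X$ and $\psi$ violate (R3). Hence $|M|\le2\eta n$. Let $v\in M\sm\{u\}$, and put $v'=\psi(v)$ if $\psi(v)\in V(A)$ and $v'=u$ otherwise. If $w\in N(v)\sm(N[v']\cup N[u])$, then the copy of $w$ in $A$ is a new vertex that is not adjacent to $\psi(v)$, so $w\in M$. By (R1), $v$ has at least $\beta^2np/2$ neighbours in $M$. If $|M|\ge2$, then $M$ spans at least $\beta^2np|M|/8$ edges, contrary to (R2).

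So $M=\{u\}$, and $\psi(u)$ is a common neighbour of an open copy of $F_u$. It therefore lies outside $S$. But a new vertex is a copy of some $w\ne u$ and has only $|N(w)\cap N(u)|<|N(u)|$ neighbours in $S$, by (R1). This is a contradiction.

Now add a matching $e_1,\dots,e_q$ disjoint from $G_0$. Join any two of its edges by a negative signal sender, and join $e_i$ to each edge of colour $i$ in $G_0$ by a positive one. Here the senders have signal edges at distance more than $n$, and all their other vertices are new. Let $G$ be the resulting graph. A copy of $H$ meets at most one signal edge of each sender. Being $3$-connected, it lies inside $G_0$ or inside a sender. Hence the colouring of $G_0$ extends to an $H$-free colouring of $G$. Moreover, every $H$-free colouring of $G$ induces the given colouring of $G_0$, up to renaming the colours.

Finally, add a vertex $v$ with neighbourhood $S$. The colours of the edges at $v$ partition $S$, so by (P1) no $H$-free colouring of $G$ extends to them. The new graph is thus $q$-Ramsey for $H$, and each of its subgraphs in $\cM_q(H)$ contains $v$.
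\end{proof}

\section{Proofs of Theorems~\ref{thm:two} and~\ref{thm:many}}\label{sec:dense}

A \emph{packing of order $k$} in $H$ consists of distinct vertices $x_1,\dots,x_k$ and distinct vertices $y_1,\dots,y_k$ such that there are no $i<j$ for which both $x_ix_j$ and $y_iy_j$ are edges. The two sequences may overlap. Let $\pi(H)$ be the largest order of a packing. The greedy argument used for cliques in~\cite{bel} extends as follows.

\begin{lemma}\label{lem:lower}
If $H$ has minimum degree $\delta\ge1$, then $s_q(H)\ge(q-1)\,\delta\,(\delta/\pi(H)-1)$.
\end{lemma}

\begin{proof}
In the pattern of Observation~\ref{obs}, take a maximal family of vertex-disjoint subgraphs of $\Gamma_1$, each a copy of some $F_u$. Put $t=\lceil\delta/\pi(H)\rceil-1$. If the family has more than $(q-1)t$ members we are done. Otherwise distribute its members among $V_2,\dots,V_q$, at most $t$ to each set, and let $V_1$ consist of the remaining vertices. By maximality, $\Gamma_1[V_1]$ contains no $F_u$. The common vertices of copies of $F_u$ and $F_{u'}$ in different colours define a packing. Hence a copy of $F_{u'}$ in $\Gamma_i[V_i]$ with $i\ge2$ would have at most $t\pi(H)<\delta$ vertices. This contradicts Observation~\ref{obs}.
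\end{proof}

We next show that $\pi(H)$ is close to $4\log_bn$ and that almost optimal packings are found everywhere. The first statement resembles the result of Chatterjee and Diaconis~\cite{cd} on common induced subgraphs of two random graphs. The second, and the way we use it, follow Bollob\'as's approach to the chromatic number~\cite{bol}. The restriction on $p$ comes from the identity $(1-p^2)^3-(1-2p^2+p^3)^2=p^2(1-p)^2(1-2p^2)$, which gives
\begin{equation}\label{eq:three}
1-2p^2+p^3\le b^{-3/2}\qquad\text{for }p\le1/\sqrt2.
\end{equation}
Given three distinct pairs $e,f,f'$, the left-hand side is the probability that neither $e$ and $f$ nor $e$ and $f'$ are both edges.

\begin{lemma}\label{lem:packing}
Fix $0<\eps<1$, let $\nu=\nu(n)=n^{1-o(1)}$, and let $p,b,H$ be as in Theorem~\ref{thm:two}. Then a.a.s.
\begin{enumerate}
\item[(i)] $\pi(H)\le(4+\eps)\log_bn$; and
\item[(ii)] for all sets $X,Y$ of at least $\nu$ vertices there is a packing of order $\lfloor(4-\eps)\log_bn\rfloor$ with all $x_i\in X$ and all $y_i\in Y$.
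\end{enumerate}
Moreover, for every fixed $0<p<1$, a.a.s.\ $\pi(G(n,p))\le7\log_bn$.
\end{lemma}

\begin{proof}
For (i), let $k=\lceil(4+\eps)\log_bn\rceil=n^{o(1)}$. There are at most $n^{k+a}(k+1)^k$ choices of two sequences of length $k$ with $k+a$ vertices in total. Fix one. The number of distinct pairs of the form $x_ix_j$ or $y_iy_j$ is
\[
2\binom k2-\binom{k-a}2\ge\frac{(k-1)(k+a)}2 .
\]
Draw an arc from $x_ix_j$ to $y_iy_j$ for all $i<j$. This arranges the pairs into directed paths, cycles and loops, so we can partition them into loops and paths consisting of two or three pairs. The conditions for a packing hold within such a part with probability $1-p$, $1-p^2$ and $1-2p^2+p^3$, respectively. By~\eqref{eq:three} this is at most $b^{-s/2}$ for a part of size $s$. The parts are independent, so the expected number of packings of order $k$ is at most
\[
\sum_{a=0}^k\big(n(k+1)b^{-(k-1)/4}\big)^{k+a}=o(1).
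\]
For arbitrary $p$ each of the three probabilities is at most $b^{-1}\le b^{-s/3}$, and the same calculation gives the last assertion of the lemma.

For (ii), let $k=\lfloor(4-\eps)\log_bn\rfloor$ and $t=\lfloor\nu/(2k)\rfloor=n^{1-o(1)}$. Given $X$ and $Y$, fix pairwise disjoint sets $X_1,\dots,X_k\se X$ and $Y_1,\dots,Y_k\se Y$ of size $t$. For each choice of $x_i\in X_i$ and $y_i\in Y_i$, being a packing is a decreasing event of probability $b^{-\binom k2}$. Suppose that two choices share $i$ of the vertices $x_1,\dots,x_k$ and $j$ of the vertices $y_1,\dots,y_k$. The two events are independent if $i,j\le1$. In general, \eqref{eq:three} shows that both occur with probability at most $b^{-2\binom k2+\frac12\binom i2+\frac12\binom j2}$. In the notation of Lemma~\ref{lem:janson},
\[
\frac{\overline\Delta}{\mu^2}\le\sum_{\max\{i,j\}\ge2}a_ia_j,
\qquad\text{where}\quad a_i=\binom ki t^{-i}b^{i(i-1)/4}\le\Big(\frac{kb^{i/4}}t\Big)^i .
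\]
For $i\le20/\eps$ we have $a_i\le n^{-i+o(1)}$, and for $20/\eps<i\le k$ we have $a_i\le n^{-\eps i/5}\le n^{-4}$. Thus the required packing fails to exist with probability at most $\exp(-n^{2-o(1)})$. There are at most $4^n$ pairs $X,Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
The lower bound follows from Lemmas~\ref{lem:lower} and~\ref{lem:packing}(i), as a.a.s.\ $\delta(H)=(1+o(1))np$. For the upper bound fix $0<\eps\le1/100$ and put
\[
L=\log_bn,\qquad k=\lfloor(4-\eps)L\rfloor,\qquad K=(4+\eps)L,\qquad r=\Big\lfloor\frac{np}{k\log n}\Big\rfloor,\qquad\nu=\frac{r^2}{2np}.
\]
Note that $\nu=n^{1-o(1)}$. A.a.s.\ $H$ satisfies the conclusions of Lemma~\ref{lem:packing} and of Lemma~\ref{lem:transfer} with $\beta=1/50$, as well as the following.
\begin{enumerate}
\item[(H1)] All degrees are $(1+o(1))np$ and all codegrees are $(1+o(1))np^2$.
\item[(H2)] Every set of at least $5\nu$ vertices contains a vertex with at least $\nu$ non-neighbours in it.
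\item[(H3)] If all components of $H[Z]$ have at most $K$ vertices, then $|Z|\le K+(2+\eps)pL$.
\end{enumerate}
The first two properties follow from Chernoff's inequality. For (H3), let $z=\lceil K+(2+\eps)pL\rceil$. A partition of a set of size $z$ into classes of size at most $K$ separates at least $z(z-K)/2$ pairs. Since $(1-p)^p\le1-p^2$, the expected number of partitioned $z$-sets without an edge between different classes is at most $(nz(1-p)^{(z-K)/2})^z\le(zn^{-\eps/2})^z=o(1)$.

Fix a vertex $u$, let $F=F_u$ and $d=v(F)$, and put $m=\lceil d/k+5\nu\rceil=(1+o(1))d/k$. We construct a pattern with colours red (colour~1) and blue (colour~2). It consists of $m$ disjoint \emph{rows}, and all pairs between different rows are blue. Each row is built as follows.
\begin{enumerate}
\item[(i)] Take a red copy $\widetilde F$ of $F$. Split its vertices into at most $2np/r$ \emph{blocks} of size at most $r$, and colour blue those non-edges of $\widetilde F$ that lie inside a block.
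\item[(ii)] Add $r$ disjoint \emph{spare sets} of size $k+1$, each spanning a blue $K_k$ and an isolated vertex.
\item[(iii)] Join every vertex of a spare set in red to all vertices of the row outside that spare set.
\end{enumerate}
All other pairs are non-edges. A row has $d+r(k+1)=(1+o(1))d$ vertices, so the pattern has $(1+o(1))n^2p^2/k$ vertices. As $\eps$ is arbitrarily small, the next two claims finish the proof.

\begin{claim}
The pattern satisfies (P2).
\end{claim}
\begin{proof}
Let $|X|>(1-\beta)n$. By (H3), the graph $H[X]$ has a component with more than $K$ vertices. In fact a.a.s.\ any two disjoint sets of $n/100$ vertices are joined by an edge, so this graph has a component with more than $0.9n$ vertices. Each red component lies in a row and is smaller than that.

Now consider a blue copy of some $H[X]$, and let $Z\se X$ be the set of vertices mapped to a given row. Each component of $H[Z]$ is mapped into a block or into a spare set. In the first case the component and its image form a packing, and in the second it has at most $k$ vertices. So (H3) applies to $Z$, and
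\[
|X|\le m\big(K+(2+\eps)pL\big)\le(1+o(1))\frac{p(4+2p+2\eps)}{4-\eps}\,n<0.97n.\qedhere
\]
\end{proof}

\begin{claim}
The pattern forces $F$.
\end{claim}
\begin{proof}
Let $V_1\cup V_2$ be a partition. Suppose first that, in some row, $V_1$ meets every spare set and misses at most $r$ vertices of $\widetilde F$. Choose a vertex of $V_1$ from each spare set, and substitute these for $r$ vertices of $\widetilde F$, including all those that $V_1$ misses. By (iii) we obtain a red copy of $F$ in $V_1$. No spare vertex has a red edge to the chosen vertex of its own spare set, and a vertex of $\widetilde F$ has at most $(1+o(1))pd+r<d$ red neighbours in the copy. So the copy is open.

Otherwise, in every row $V_2$ contains a whole spare set or more than $r$ vertices of $\widetilde F$. In the first case let $B$ be the blue clique of that spare set and $z$ its remaining vertex. In the second case some block contains a set $B\se V_2$ of size at least $\nu$, and another block contains a vertex $z\in V_2$. In both cases no vertex of the row has blue edges to both $z$ and $B$, and
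\begin{equation}\label{eq:piece}
\begin{gathered}
\text{every set of at least $\nu$ vertices of $F$ has a $k$-subset $A$}\\
\text{such that $F[A]$ embeds into the blue graph on $B$.}
\end{gathered}
\end{equation}
This is trivial in the first case and follows from Lemma~\ref{lem:packing}(ii) in the second.

We embed $F$ row by row. As long as at least $5\nu$ vertices are not embedded, use (H2) to pick one of them, say $w$, with at least $\nu$ non-neighbours among them. Apply~\eqref{eq:piece} to these non-neighbours and a new row, embed $F[A]$ into $B$, and map $w$ to $z$. Then \emph{freeze} $w$ and one vertex of $A$. This stage uses at most $d/k$ rows, so at its end there are more unused rows than vertices without an image.

For each unused row in turn, choose a vertex $w$ that is not frozen, taking one without an image if possible. Choose also a non-neighbour $w'$ of $w$ in $F$ that is not frozen. This can be done because at most $2m=o(d)$ vertices are ever frozen, whereas $w$ has at least $d/4$ non-neighbours in $F$ by (H1). Discard any previous images of $w$ and $w'$, map $w$ to $z$ and $w'$ into $B$, and freeze both.

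In the end all of $F$ is embedded in $V_2$, and all its edges are blue. In every row the image contains $z$ and a vertex of $B$, so no row contains a blue common neighbour. Hence the copy is open.
\end{proof}
This completes the proof of Theorem~\ref{thm:two}.
\end{proof}

For more colours we place random multipartite graphs on the lines of a finite plane. This device is familiar from the case of cliques, see~\cite{dr,fglps,hrs}. We add special vertices to keep the copies open.

\begin{proof}[Proof of Theorem~\ref{thm:many}]
The lower bound follows from Lemmas~\ref{lem:lower} and~\ref{lem:packing}. For the upper bound choose constants $0<\beta,\gamma<1$ with $(1+\gamma)^2p<1-\beta$, and put
\[
\alpha=2\log_{1/(1-p)}n,\qquad g=\lceil\log^2n\rceil,\qquad h_0=\Big\lceil\frac{(1+\gamma)np}{g\alpha}\Big\rceil,\qquad h=\lceil(1+\gamma)h_0\rceil .
\]
A.a.s.\ the density between any two disjoint sets of at least $n/\log^3n$ vertices is at least $p/2$, no independent set is larger than $\alpha$, and every set of at least $n/\log^4n$ vertices contains an independent set of size $(1-o(1))\alpha$. The last fact goes back to~\cite{bol}. It also follows from the calculation for Lemma~\ref{lem:packing}(ii), with a single sequence and $a_i=\binom kit^{-i}(1-p)^{-\binom i2}$.

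Fix a vertex $u$, expose its neighbourhood, and pick $w_1,\dots,w_g$ in $F=F_u$. A.a.s.\ each other vertex of $F$ is non-adjacent to some $w_j$. Assign it to such a $w_j$ uniformly at random, and let $X_j$ be the set of vertices assigned to $w_j$. By symmetry and Chernoff's inequality, a.a.s.\ $|X_j|\le(1+o(1))np/g$ for all $j$. Remove largest independent sets from $X_j$ until fewer than $n/\log^4n=o(h_0)$ vertices are left, and treat these as singletons. This splits $X_j$ into at most $h_0$ independent sets.

Let $C=C(q,\gamma)$ be large and let $m$ be a prime with $Cgh\le m\le2Cgh$. In the affine plane of order $m$, give each colour its own $g^2$ parallel classes of lines. For every coloured line $\ell$ and every point of $\ell$, choose a \emph{label} in $[g]\times[h]$ uniformly and independently. Call $\ell$ \emph{good} for a set $P$ of points if, for each $j\in[g]$, at least $h_0$ labels with first coordinate $j$ occur on $P\cap\ell$.

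Let $|P|\ge m^2/q$. Every parallel class contains at least $m/(2q)$ lines with at least $m/(2q)$ points of $P$ each. If such a line is not good then, for some $j$, it misses at least $h-h_0\ge\gamma h/3$ labels with first coordinate $j$. This has probability at most $g2^he^{-\gamma m/(6qg)}\le e^{-\gamma m/(12qg)}$. So a given colour has no good line with probability at most $e^{-\gamma gm^2/(24q^2)}=o(2^{-m^2})$. We may therefore fix the labels so that every such $P$ has a good line in every colour.

Replace each point by a \emph{cell}, which is a copy of $\{0,1\}^q\times[q\lceil\alpha\rceil]$. Call a vertex \emph{$i$-special} if its $i$th bit is $1$. Consider two vertices whose cells lie on a line of colour $i$ and have different labels on it. Join them in $\Gamma_i$ if the labels differ in the first coordinate, or if neither vertex is $i$-special. This defines a colour pattern on $O(m^2\alpha)=O(n^2/\log n)$ vertices. A point lies on $g^2$ lines of colour $i$, and hence
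\begin{equation}\label{eq:off}
\text{a vertex outside the cells of a line has $O(\log^5n)$ neighbours in these cells in $\Gamma_i$.}
\end{equation}
It remains to check the conditions of Lemma~\ref{lem:transfer}.

For (P1), take a partition $V_1\cup\dots\cup V_q$. In a given cell, assign to each bit string a colour $i$ such that $V_i$ contains at least $\alpha$ vertices with this string. For some $i$, two strings of colour $i$ differ in the $i$th bit. Indeed, otherwise we could choose a string that, for every $i$, differs in the $i$th bit from all strings of colour $i$, and it would have no colour. By the pigeonhole principle there are a colour $i$ and a set $P$ of at least $m^2/q$ points in whose cells $V_i$ contains an $i$-special vertex and at least $\alpha$ vertices that are not $i$-special.

Let $\ell$ be a line of colour $i$ that is good for $P$. For every $j$ choose $h_0$ points of $P\cap\ell$ with distinct labels having first coordinate $j$. Map the independent sets forming $X_j$ to vertices of $V_i$ that are not $i$-special, using one of these cells for each set. Map $w_j$ to an $i$-special vertex of $V_i$ in one of these cells. As $w_j$ has no neighbour in $X_j$, this gives a copy of $F$ in $\Gamma_i[V_i]$. A vertex whose cell lies on $\ell$, with first coordinate $j$, is not adjacent to the image of $w_j$. Together with~\eqref{eq:off} this shows that the copy is open.

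For (P2), suppose that $\Gamma_i$ contains a copy of $H[X]$ with $|X|>(1-\beta)n$. Some vertex has degree $\Omega(n)$ in this copy, so some line $\ell$ of colour $i$ carries $\Omega(n/g^2)$ of its vertices. By~\eqref{eq:off}, each vertex of the copy off $\ell$ has $O(\log^5n)$ neighbours among them. By Chernoff's inequality, the density bound $p/2$ above holds a.a.s.\ even for sets of size $n/\log^5n$, so only $o(n)$ vertices of the copy lie off $\ell$. Vertices on $\ell$ with the same label form an independent set. Therefore $|X|\le gh\alpha+o(n)=(1+\gamma)^2pn+o(n)$, a contradiction.
\end{proof}

\section{Ramsey simplicity results}\label{sec:simple}

To prove Theorem~\ref{thm:simple}(a) we need a pattern on $q(d-1)+1$ vertices, where $d=\delta(H)$, in which every $d$-set contains a spanning copy of $F_u$ in every colour. A random pattern will do, because $F_u$ has many vertices of low degree, which we can embed last.

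Fix constants $0<\rho<1$ and $0<\xi<1/4$. Call a graph $F$ on $d$ vertices \emph{tapered} if $\Delta(F)\le\log^2d$ and $V(F)$ has a partition $C_1\cup\dots\cup C_{J+1}$ with $J\le\log^8d$ such that $C_{J+1}$ consists of isolated vertices and, for every $j\le J$,
\begin{enumerate}
\item[(T1)] the vertices of $C_j$ are at pairwise distance at least $3$;
\item[(T2)] all vertices of $C_j$ have the same number $D_j$ of neighbours in $C_1\cup\dots\cup C_{j-1}$; and
\item[(T3)] $t_j\rho^{D_j}\ge d^\xi$, where $t_j=|C_{j+1}|+\dots+|C_{J+1}|$.
\end{enumerate}

\begin{lemma}\label{lem:tapered}
Let $\kappa=\max\{1,\log(1/\rho)\}$ and $\lambda=(1-4\xi)(\log d)/\kappa$. Then $F\sim G(d,\lambda/d)$ is tapered with probability $1-d^{-\omega(1)}$.
\end{lemma}

\begin{proof}
Each property of $F$ stated in this proof fails with probability $d^{-\omega(1)}$. By Chernoff's inequality, $\Delta(F)\le\log^2d$. Moreover, every subgraph has average degree at most $(1+\xi)\lambda$. Indeed, the probability that some $s$-set violates this is at most $2^de^{-\xi^2\lambda s/6}$ if $s\ge d/e^3$, and at most $(ed/s)^s(es/d)^{\lambda s/2}\le(s/d)^{(\lambda-4)s/3}$ otherwise.

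Fix a set $W$ of $\lfloor d/\log^2d\rfloor$ vertices. It spans $o(|W|)$ edges in expectation, so at least half of its vertices are isolated in $F[W]$. Given $F[W]$, the degrees of these vertices are independent with distribution $\mathrm{Bin}(d-|W|,\lambda/d)$. For $0\le j\le\lambda$, such a degree equals $j$ with probability $(1+o(1))e^{-\lambda}\lambda^j/j!\ge d^{-o(1)}e^{j-\lambda}$. Let $I_j$ be the set of these vertices that have degree $j$. Since $de^{-\lambda}\ge d^{4\xi}$, Chernoff's inequality gives
\[
|I_j|\ge d^{1-o(1)}e^{j-\lambda}\qquad\text{for all }0\le j\le\lambda .
\]

Delete these sets from $F$. From the rest, repeatedly remove all vertices whose current degree is at most $(1+2\xi)\lambda$. Each round removes a constant proportion of the vertices, so we obtain $O(\log d)$ layers. List them in reverse order of removal, followed by $I_{\lfloor\lambda\rfloor},\dots,I_1,I_0$. Let $C_{J+1}=I_0$. Split every other layer into at most $\log^4d+1$ classes satisfying (T1), by colouring the square of $F$ greedily, and split these further according to the number of neighbours in earlier classes. This gives (T1), (T2) and $J\le\log^8d$.

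If $C_j$ comes from one of the removal rounds, then $t_j\ge|I_{\lfloor\lambda\rfloor}|\ge d^{1-o(1)}$ and $\rho^{D_j}\ge e^{-\kappa(1+2\xi)\lambda}\ge d^{2\xi-1}$. If $C_j\se I_i$ with $i\ge1$, then
\[
t_j\rho^{D_j}\ge|I_{i-1}|\rho^i\ge d^{1-o(1)}e^{i-\lambda}\rho^i\ge d^{1-o(1)}e^{-\kappa\lambda}=d^{4\xi-o(1)}.
\]
So (T3) holds as well.
\end{proof}

We embed tapered graphs class by class using matchings, as Alon and F\"uredi~\cite{af} do for graphs of bounded degree. Vertices for which a first attempt fails go to a reservoir, in the spirit of~\cite{cfns}.

\begin{lemma}\label{lem:embed}
Fix $q$, let $d\le N\le qd$ and let $\Gamma\sim G(N,\rho)$. Then a.a.s.\ $\Gamma[T]$ contains every tapered graph on $d$ vertices, for every set $T$ of $d$ vertices.
\end{lemma}

\begin{proof}
Put $\tau=\log^{-3}d$. Let $\cZ$ be a list of pairwise disjoint $D$-sets of vertices, where $0\le D\le\log^2d$, and let $X$ be a set of vertices disjoint from them. Let $I(\cZ,X)$ count the pairs $(Z,x)\in\cZ\times X$ with $Z\se N(x)$. This is a binomial random variable, so
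\begin{equation}\label{eq:disc}
\big|I(\cZ,X)-\rho^D|\cZ||X|\big|\le\tau\rho^D|\cZ||X|+(|\cZ|+|X|)\log^7d
\end{equation}
fails with probability at most $2\exp(-(|\cZ|+|X|)(\log^4d)/3)$. There are at most $N^{D|\cZ|+|X|}$ choices with given sizes, so we may assume that~\eqref{eq:disc} always holds.

Call a vertex \emph{poor} for a set $X$ if it has fewer than $(1-3\tau)\rho|X|$ neighbours in $X$. If $|X|\ge d^{\xi/2}$, then at most $\log^{11}d$ vertices are poor for $X$. Otherwise $\lceil\log^{11}d\rceil$ of them, together with the rest of $X$, would violate~\eqref{eq:disc} for $D=1$.

Let $T$ and a tapered graph $F$ be given. Choose disjoint sets $R_1,\dots,R_J\se T$ with $|R_j|=\lfloor t_j/J\rfloor$. We embed $C_1,\dots,C_J$ into $T$ in this order, and we do not use $R_j$ before step $j$. For a vertex $v\in C_i$, $i\le J$, that is not yet embedded, let $R(v)$ be the set of vertices of $R_i$ adjacent to the images of all embedded neighbours of $v$. We maintain
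\begin{equation}\label{eq:inv}
|R(v)|\ge\big((1-3\tau)\rho\big)^a|R_i|,\quad\text{where $a$ is the number of embedded neighbours of $v$.}
\end{equation}
Since $a\le D_i\le\log^2d$, this and (T3) give $|R(v)|\ge d^{\xi-o(1)}$.

Consider step $j$. For $v\in C_j$ let $Z_v$ be the set of images of its embedded neighbours. By (T1) and (T2) these are disjoint $D_j$-sets. Say that an unused vertex $x$ is \emph{allowed} for $v$ if $Z_v\se N(x)$ and $x$ is not poor for $R(w)$ for any neighbour $w$ of $v$ in a later class. The second condition excludes at most $\log^{13}d$ vertices. Every later vertex has at most one neighbour in $C_j$, so mapping $C_j$ to distinct allowed vertices preserves~\eqref{eq:inv}.

There are $|C_j|+t_j$ unused vertices in $T$, and at most $t_j$ of them lie in $R_j\cup\dots\cup R_J$. Take a maximal matching of allowed pairs between $C_j$ and the other unused vertices. Let $U\se C_j$ be the set of unmatched vertices. There are at least $|U|$ unmatched vertices on the other side, and none is allowed for a vertex of $U$. Applying~\eqref{eq:disc} to $|U|$ of them gives $\rho^{D_j}|U|^2/2\le|U|(\log^{13}d+2\log^7d)$, so
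\[
\rho^{D_j}|U|\le3\log^{13}d .
\]
We match $U$ into $R_j$ by Hall's theorem. Every $v\in U$ has at least $d^{\xi-o(1)}$ allowed vertices there. If fewer than $|U'|$ vertices of $R_j$ were allowed for members of some set $U'\se U$, then~\eqref{eq:disc} would give
\[
|U'|\,d^{\xi-o(1)}\le2\rho^{D_j}|U'|^2+2|U'|\log^7d\le7|U'|\log^{13}d,
\]
which is false for large $d$. This completes step $j$. At the end, the isolated vertices in $C_{J+1}$ take the remaining places in $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
A.a.s.\ all degrees of $H$ are $(1+o(1))np$.

For (a), choose $\xi>0$ small and $\rho<1/q$ close to $1/q$ so that, with $\kappa$ as in Lemma~\ref{lem:tapered}, we have $(1-4\xi)/\kappa\ge(1-\eps/2)/\max\{1,\log q\}$. If $d=(1+o(1))np$, then $dp\le\lambda$. Indeed, $dp\le2$ for $p\le n^{-1/2}$, and $\log d\ge(1/2-o(1))\log n$ for larger $p$. Given a neighbourhood $N(u)$ of size $d$, the graph $F_u$ is distributed as $G(d,p)$ and can be coupled to be a spanning subgraph of $G(d,\lambda/d)$. As $d\ge n^{0.1}/2$, Lemma~\ref{lem:tapered} and a union bound show that a.a.s.\ every $F_u$ is a spanning subgraph of a tapered graph.

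Fix such an $H$ that also satisfies Lemma~\ref{lem:transfer} with $\beta=1/2$, and let $u$ have degree $d=\delta(H)$. On a set $S$ of size $q(d-1)+1$, let each pair independently receive each colour with probability $\rho$ and no colour with probability $1-q\rho$. With positive probability all colour classes satisfy Lemma~\ref{lem:embed} and have maximum degree less than $d$. Then every partition of $S$ has a class $V_i$ of size at least $d$, the graph $\Gamma_i[V_i]$ contains a copy of $F_u$, and this copy is open by the degree bound. So (P1) holds, and (P2) holds because $|S|=o(n)$. Hence $s_q(H)\le q(d-1)+1$, which matches~\eqref{eq:trivial}.

For (b) we refine the argument for non-simplicity in~\cite{bcdg}. Suppose that $H$ is $q$-Ramsey simple with minimum degree $d$, and take the pattern of Observation~\ref{obs}. A vertex $x\in S$ has at most $d-1$ neighbours in some $\Gamma_i$, and thus at least $d-1$ non-neighbours. Let $V_i$ consist of $x$ and $d-1$ of its non-neighbours in $\Gamma_i$, and divide the other vertices into $q-1$ classes of size $d-1$. These classes are too small to contain any $F_u$, so $\Gamma_i[V_i]$ contains a spanning copy of some $F_u$. Thus there is a vertex $u$ of minimum degree such that $F_u$ has an isolated vertex. We show that a.a.s.\ there is no such vertex.

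If $np^2\ge3\log n$, then a.a.s.\ any two vertices have a common neighbour, and we are done. Otherwise let $D$ be the least integer with $\Pr(\deg(u)\le D)\ge(\log n)/n$. Then $D=(1-o(1))np$. The probabilities of the degrees $D$ and $D-1$ have ratio $1+o(1)$, so $\Pr(\deg(u)\le D)\le3(\log n)/n$. For distinct $u$ and $v$, the indicators of $\deg(u)\le D$ and $\deg(v)\le D$ have covariance
\[
p(1-p)\Pr(\mathrm{Bin}(n-2,p)=D)^2=o\big(\Pr(\deg(u)\le D)^2\big).
\]
By Chebyshev's inequality, a.a.s.\ $\delta(H)\le D$. Given $N(u)$ of size $d=(1-o(1))np$, the graph $F_u$ has an isolated vertex with probability at most $d(1-p)^{d-1}\le n^{-\eps/2+o(1)}$. So the expected number of vertices $u$ with $(1-o(1))np\le\deg(u)\le D$ for which $F_u$ has an isolated vertex is at most $3n^{-\eps/2+o(1)}\log n=o(1)$.
\end{proof}

\section{Concluding remarks}

\noindent{\bf The constant for more colours.}\\
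For almost every $H$, Lemma~\ref{lem:lower} and Theorem~\ref{thm:two} give $s_q(H)\ge(q-1-o(1))s_2(H)$. The constant in our upper bound for $q\ge3$ is much larger.
\begin{problem}
For fixed $q\ge3$, determine $s_q(G(n,1/2))$ asymptotically.
\end{problem}

\medskip
\noindent{\bf Other densities.}\\
Inequality~\eqref{eq:three} enters both parts of Lemma~\ref{lem:packing} and is false for $p>1/\sqrt2$. For such $p$ we obtain only the order of $s_2(G(n,p))$. At the other end, the spare sets become too expensive when $p$ is a sufficiently small power of $n$.
\begin{problem}
Determine the order of $s_2(G(n,n^{-c}))$ for every $0<c<1/2$.
\end{problem}

\medskip
\noindent{\bf The threshold for more colours.}\\
For $q\ge3$ the two bounds on $np^2$ in Theorem~\ref{thm:simple} differ by a factor of $\log q$.
\begin{question}
Does $q$-Ramsey simplicity have a sharp threshold for every fixed $q\ge3$, and if so, does its location depend on $q$?
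\end{question}

\begin{thebibliography}{99}\small
\bibitem{af} N. Alon and Z. F\"uredi, Spanning subgraphs of random graphs, \emph{Graphs Combin.} 8 (1992).
\bibitem{amsv} Y. Attwa, S. Mattheus, T. Szab\'o and J. Verstra\"ete, Improved bounds for the minimum degree of minimal multicolor Ramsey graphs, arXiv:2510.09068.
\bibitem{bol} B. Bollob\'as, The chromatic number of random graphs, \emph{Combinatorica} 8 (1988).
\bibitem{bcdg} S. Boyadzhiyska, D. Clemens, S. Das and P. Gupta, Ramsey simplicity of random graphs, \emph{Combin. Probab. Comput.} 34 (2025).
\bibitem{bel} S. A. Burr, P. Erd\H{o}s and L. Lov\'asz, On graphs of Ramsey type, \emph{Ars Combin.} 1 (1976).
\bibitem{bnr} S. A. Burr, J. Ne\v{s}et\v{r}il and V. R\"odl, On the use of senders in generalized Ramsey theory for graphs, \emph{Discrete Math.} 54 (1985).
\bibitem{cd} S. Chatterjee and P. Diaconis, Isomorphisms between random graphs, \emph{J. Combin. Theory Ser. B} 160 (2023).
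\bibitem{clr} D. Clemens, A. Liebenau and D. Reding, On minimal Ramsey graphs and Ramsey equivalence in multiple colours, arXiv:1809.09232.
\bibitem{cfns} D. Conlon, A. Ferber, R. Nenadov and N. \v{S}kori\'c, Almost-spanning universality in random graphs, \emph{Random Structures Algorithms} 50 (2017).
\bibitem{dr} A. Dudek and V. R\"odl, On $K_s$-free subgraphs in $K_{s+k}$-free graphs and vertex Folkman numbers, \emph{Combinatorica} 31 (2011).
\bibitem{fglps} J. Fox, A. Grinshpun, A. Liebenau, Y. Person and T. Szab\'o, On the minimum degree of minimal Ramsey graphs for multiple colours, \emph{J. Combin. Theory Ser. B} 120 (2016).
\bibitem{fl} J. Fox and K. Lin, The minimum degree of Ramsey-minimal graphs, \emph{J. Graph Theory} 54 (2007).
\bibitem{gr} A. Grinshpun, \emph{Some problems in graph Ramsey theory}, PhD thesis, MIT, 2015.
\bibitem{grs} A. Grinshpun, R. Raina and R. Sengupta, Minimum degrees of minimal Ramsey graphs for almost-cliques, \emph{J. Graph Theory} 85 (2017).
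\bibitem{hrs} H. H\`an, V. R\"odl and T. Szab\'o, Vertex Folkman numbers and the minimum degree of minimal Ramsey graphs, \emph{SIAM J. Discrete Math.} 32 (2018).
\bibitem{rw} O. Riordan and L. Warnke, The Janson inequalities for general up-sets, \emph{Random Structures Algorithms} 46 (2015).
\bibitem{rs} V. R\"odl and M. Siggers, On Ramsey minimal graphs, \emph{SIAM J. Discrete Math.} 22 (2008).
\bibitem{szz} T. Szab\'o, P. Zumstein and S. Z\"urcher, On the minimum degree of minimal Ramsey graphs, \emph{J. Graph Theory} 64 (2010).
\end{thebibliography}

\end{document}
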